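\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{a4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{Def}{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{{\bf 1}}

\begin{document}
\title{On nodal circles of spherical harmonics\\ and a conjecture of Stieltjes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that a circle on the two-dimensional sphere lies in the nodal sets of spherical harmonics of infinitely many degrees if and only if it is a great circle. This is deduced from an irreducibility theorem for the derivatives of the Legendre polynomials. The same method proves Stieltjes' conjecture of 1890: the polynomials $P_{2j}(x)$ and $P_{2j+1}(x)/x$ are irreducible over $\Q$ for every $j\geq1$.
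\end{abstract}

\section{Nodal Circle Problem}

The {\it persistent nodal curve problem} asks which curves on a compact surface can carry the zeros of Laplace eigenfunctions with arbitrarily large eigenvalues. A sensor moving along such a curve is blind to infinitely many modes of vibration. On the flat torus $\R^2/\Z^2$, Bourgain and Rudnick \cite{BR} proved that the only such real analytic curves are arcs of closed geodesics. The question for the sphere was left open, see also \cite{Ag}.

On the sphere, the problem is difficult already for circles. If a circle is written as the parallel at height $x_0\ne0$, the {\it nodal circle problem} is to decide whether the equation
\begin{equation}\label{eq}
P_l^{(m)}(x_0)=0,\qquad 0\leq m\leq l,
\end{equation}
can have infinitely many solutions $(l,m)$. Here $P_l^{(m)}$ is the $m$-th derivative of the Legendre polynomial $P_l$. The closest earlier results known to us are the following.

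(i) In a letter to Hermite of 1890, Stieltjes \cite{St} conjectured that $P_l$ is irreducible over $\Q$, apart from the factor $x$ when $l$ is odd. This would settle the case $m=0$ of (\ref{eq}). Holt \cite{Ho}, Ille \cite{Il}, Wahab \cite{Wa} and others confirmed the conjecture for degrees of special forms, for instance for those very close to a prime. An account is given in \cite{CH}.

(ii) For $m=0$, Mangoubi and Weller Kadets \cite{MK} proved a sublinear bound for the number of solutions of (\ref{eq}) up to a given degree.

(iii) Mangoubi and Weller Weiser \cite{MW} asked whether the harmonic functions vanishing on a non-degenerate quadratic harmonic cone in $\R^3$ form a finite-dimensional space. They gave arithmetic evidence for this in the case of the right circular harmonic cone, which corresponds to $x_0^2=1/3$.

Below we solve the nodal circle problem for every circle, and we prove Stieltjes' conjecture for every degree.

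The scheme of proof resembles one in the work of Rashkovskii, Ulanovskii and Zlotnikov on mobile sampling \cite[Section 11]{RUZ}. They show that certain families of circles are uniqueness sets in three steps. A function that vanishes on a real circle must vanish on the whole irreducible complex curve through it. By Lelong's inequality, this curve cannot be small. Jensen's formula then turns its size into more growth than the function has. Our argument has analogous steps over $\Q$. If (\ref{eq}) holds for one parallel, it holds for all conjugate parallels. The size of this family is measured by the leading coefficient of a minimal polynomial, which has a universal lower bound. The place of Jensen's formula is taken by its arithmetic counterpart, the product formula, which we apply to the weights of Gaussian quadrature.

Sections 2 and 3 fix the polynomials and the notation, and Section 4 contains the classical part of the argument. The results are stated in Section 5. Section 6 reduces the geometric statements to irreducibility, which is proved in Sections 7--9. Spheres of higher dimension are discussed in Section 10.

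\section{Legendre and Jacobi polynomials}

Write the points of the unit sphere $S^2$ as $(\sqrt{1-x^2}\cos\varphi,\sqrt{1-x^2}\sin\varphi,x)$. The space $\HH_l$ of spherical harmonics of degree $l$ is spanned by the functions
\begin{equation}\label{basis}
(1-x^2)^{m/2}P_l^{(m)}(x)\,e^{\pm im\varphi},\qquad 0\leq m\leq l.
\end{equation}

\begin{Def}
Let $m\geq0$ and $n:=l-m\geq2$.

{\rm 1}. Set $L_{l,m}(x):=P_l^{(m)}(x)$ if $n$ is even, and $L_{l,m}(x):=P_l^{(m)}(x)/x$ if $n$ is odd. This polynomial has degree $2\lfloor n/2\rfloor$.

{\rm 2}. Let $P_n^{(m,m)}$ be the Jacobi polynomial. Set
$$
J(t):=P_n^{(m,m)}(1-2t),\qquad \omega(t):=t(1-t),\qquad \kappa:=\frac{(l!)^2}{(l-m)!\,(l+m)!}.
$$
\end{Def}

We use the following standard facts, see \cite[Chapters III and IV]{Sz}. The polynomial $J$ is a rational multiple of $P_l^{(m)}(1-2t)$. It has $n$ simple zeros, all in $(0,1)$, and it satisfies
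\begin{equation}\label{ode}
\omega J''+(m+1)\omega'J'+n(l+m+1)J=0,\qquad J(1-t)=(-1)^nJ(t).
\end{equation}
It has the expansions
\begin{equation}\label{mono}
J(t)=\sum_{j=0}^n\binom{l}{n-j}\binom{l+m+j}{j}(-t)^j=\kappa\sum_{j=0}^n\binom nj\binom{l+m+j}{l}(-t)^j
\end{equation}
and
\begin{equation}\label{bern}
J(t)=\sum_{j=0}^n\binom lj\binom l{j+m}(-t)^j(1-t)^{n-j}.
\end{equation}
The second form in (\ref{mono}) is obtained from the first by regrouping the factorials.

The Gauss--Jacobi quadrature formula \cite[Theorem 3.4.1 and (15.3.1)]{Sz} states that
\begin{equation}\label{gauss}
\int_0^1f\,\omega^m\,dt=\sum_{y:\,J(y)=0}\lambda(y)f(y),\qquad \lambda(y):=\frac{\kappa}{\omega(y)J'(y)^2},
\end{equation}
for every polynomial $f$ of degree at most $2n-1$. The choice $f=1$ gives
\begin{equation}\label{real}
0<\lambda(y)\leq4^{-m}.
\end{equation}

\section{Notations}

The letters $p,q$ denote primes. For $X\geq1$ we set $e_p(X):=\lfloor\log X/\log p\rfloor$. Chebyshev's functions are $\vartheta(X):=\sum_{p\leq X}\log p$ and $\psi(X):=\sum_pe_p(X)\log p$. We write $\chi(j)=1$ if the integer $j$ is odd and $\chi(j)=0$ if it is even. The indicator of a condition $A$ is $\one_A$.

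For each $p$ we fix an extension $v_p$ of the $p$-adic valuation to the algebraic numbers, with $v_p(p)=1$, and set $v_p^-(y):=\max\{0,-v_p(y)\}$. If $y\ne0$ has degree at most $k$ over $\Q$, then
\begin{equation}\label{ram}
v_p(y)=0\quad\mbox{or}\quad|v_p(y)|\geq1/k.
\end{equation}
For a polynomial $f$, we denote by $v_p(f)$ the least valuation of its coefficients. By Gauss' lemma, $v_p(f_1f_2)=v_p(f_1)+v_p(f_2)$.

\section{Large Irreducible Factors}

\begin{Def}
An admissible divisor of $J$ is a primitive polynomial
\begin{equation}\label{g}
g(t)=a(t-y_1)\cdots(t-y_k)\in\Z[t],\qquad a>0,\quad k\geq1,
\end{equation}
which divides $J$ and satisfies $g(1/2)\ne0$.
\end{Def}

An Eisenstein-type argument, which for $m=0$ goes back to Holt and Ille, shows that $J$ has an irreducible factor of nearly full degree. We need it in the following form.

\begin{proposition}\label{p1}
Let $q$ be a prime with $l+m<q<2l$. If $L_{l,m}$ is reducible over $\Q$, then $J$ has an admissible divisor of degree
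$$
k\leq q-1-2m-2\lceil n/2\rceil<q-(l+m).
$$
\end{proposition}

{\it Proof.} Set $j_0:=q-l-m-1$. By the first form in (\ref{mono}), the coefficient of $t^j$ in $J$ has $q$-adic valuation $0$ for $j\leq j_0$ and $1$ for $j_0<j\leq n$. Hence the Newton polygon of $J$ has a side from $(j_0,0)$ to $(n,1)$, and $J$ has a zero $y$ with $v_q(y)=-1/(2l+1-q)$. By (\ref{ram}), the degree of $y$ is at least $2l+1-q\geq2$. In particular, $y\ne1/2$.

Divide $L_{l,m}(1-2t)$ by the minimal polynomial of $y$. The quotient is not constant, does not vanish at $1/2$, and has degree at most $2\lfloor n/2\rfloor-(2l+1-q)$, which is the stated bound. A rational multiple of it is an admissible divisor. \hfill$\Box$

\medskip
Thus the whole difficulty is to exclude factors of small degree. About primes we will use Bertrand's postulate, the prime number theorem and two explicit results:

\begin{proposition}\label{p2}
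{\rm (i) (\cite{Na})} For every $n\geq25$ there is a prime $q$ with $n<q\leq6n/5$.

{\rm (ii) (\cite[Theorem 12]{RS})} One has $\psi(X)<1.04X$ for all $X\geq1$.
\end{proposition}

\section{Results}

\subsection{Circles on the sphere}

After a rotation, every circle on $S^2$ is a parallel $T=\{x=x_0\}$ with $0\leq x_0<1$. Set
$$
N(T):=\sum_{l=0}^\infty\dim\{Y\in\HH_l:\ Y|_T=0\}.
$$

\begin{theorem}\label{t1}
One has $N(T)=\infty$ if and only if $T$ is a great circle. Moreover, for every $0<\delta<1$ there is a constant $C(\delta)$ such that $N(T)\leq C(\delta)$ whenever $x_0\geq\delta$.
\end{theorem}

By analyticity, every arc of a circle which is not a great circle is therefore a uniqueness set for $\HH_l$ for all but finitely many $l$. We also obtain an answer to the question of \cite{MW} for circular cones:

\begin{corollary}\label{c1}
Let $K\subset\R^3$ be a right circular cone which is not a plane, and let $B$ be a ball centered at its vertex. The harmonic functions in $B$ that vanish on $K\cap B$ form a finite-dimensional space of polynomials.
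\end{corollary}

\subsection{Legendre polynomials}

\begin{theorem}\label{t2}
For every $l\geq2$, the polynomial $L_{l,0}$ is irreducible over $\Q$.
\end{theorem}

So a non-zero root of $P_l$ determines $\lfloor l/2\rfloor$. Since consecutive orthogonal polynomials have no common zeros, we get

\begin{corollary}\label{c2}
Two distinct Legendre polynomials have no common zero other than $0$.
\end{corollary}

\subsection{Derivatives of Legendre polynomials}

\begin{theorem}\label{t3}
For every $0<\epsilon<1$ there exists $l_0(\epsilon)$ such that $L_{l,m}$ is irreducible over $\Q$ whenever $l\geq l_0(\epsilon)$ and $0\leq m\leq(1-\epsilon)l$.
\end{theorem}

\subsection{Remarks}

Some restriction on $m$ is needed in Theorem \ref{t3}. Indeed, $L_{l,l-2}$ is a multiple of $(2l-1)x^2-1$, which is reducible whenever $2l-1$ is a square. On the other hand, a result for each fixed $m$ would not suffice for Theorem \ref{t1}, since in (\ref{eq}) the order $m$ may grow proportionally to $l$.

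Our method depends on the rotational symmetry of a circle. We do not settle the persistent nodal curve problem for the other curves on $S^2$, nor the question of \cite{MW} for non-circular quadratic cones.

\section{Nodal Circles versus Irreducibility}

Here we deduce Theorem \ref{t1} and Corollary \ref{c1} from Theorem \ref{t3}.

Write $P_l^{(m)}(x)=\sum_jc_jx^j$. In the variable $x=1-2t$, the differential equation (\ref{ode}) gives
\begin{equation}\label{rec}
(j+1)(j+2)\,c_{j+2}=(j-n)(j+l+m+1)\,c_j.
\end{equation}
In particular,
\begin{equation}\label{second}
\frac{c_{n-2}}{c_n}=-\frac{n(n-1)}{2(2l-1)}.
\end{equation}

\begin{proposition}\label{p3}
For every $0<\delta<1$ there exists $l_1(\delta)$ such that, for each $x_0\in[\delta,1)$, equation {\rm(\ref{eq})} has at most two solutions $(l,m)$ with $l\geq l_1(\delta)$.
\end{proposition}

{\it Proof.} Let $(l,m)$ be a solution. Since $x_0\ne0$, we have $n\geq2$. We claim that
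\begin{equation}\label{turn}
m^2<l(l+1)(1-x_0^2).
\end{equation}
This is clear for $m=0$. For $m\geq1$, the function $u=(1-x^2)^{m/2}P_l^{(m)}$ vanishes at $x_0$ and at $1$. Multiplying the associated Legendre equation for $u$ by $u$ and integrating by parts, we get
$$
\int_{x_0}^1\Big(l(l+1)-\frac{m^2}{1-x^2}\Big)u^2\,dx=\int_{x_0}^1(1-x^2)(u')^2\,dx>0.
$$
The bracket on the left decreases in $x$, so it is positive at $x_0$. This is (\ref{turn}).

By (\ref{turn}), we have $m\leq(1-\delta^2/4)l$ when $l$ is large in terms of $\delta$. Theorem \ref{t3} then shows that for $l\geq l_1(\delta)$ the polynomial $L_{l,m}$ is a constant multiple of the minimal polynomial of $x_0$. The degree of the latter leaves two possibilities for $n$. For each of them, (\ref{second}) determines $l$. \hfill$\Box$

\medskip
A linear combination of the functions (\ref{basis}) vanishes on $T=\{x=x_0\}$ if and only if it involves only those $m$ for which (\ref{eq}) holds. If $x_0=0$, then $m=l-1$ is such an order for every $l\geq1$, so $N(T)=\infty$. If $x_0\geq\delta$, Proposition \ref{p3} gives $N(T)\leq l_1(\delta)^2+4$. This proves Theorem \ref{t1}.

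To obtain Corollary \ref{c1}, expand a harmonic function into homogeneous harmonic polynomials about the vertex of $K$. If the function vanishes on $K\cap B$, then every term vanishes on $K$, and Theorem \ref{t1} applies.

\section{Auxiliary Results for the Proofs of Theorems \ref{t2} and \ref{t3}}

Throughout this section, $g$ is an admissible divisor of $J$, written as in (\ref{g}). Since $g$ is primitive, Gauss' lemma gives
\begin{equation}\label{lead}
\sum_{i=1}^kv_p^-(y_i)=v_p(a)\quad\mbox{for every }p.
\end{equation}

The product $\lambda(y_1)\cdots\lambda(y_k)$ is symmetric in the zeros of $g$, so it is a positive rational number. Factoring it into primes and using (\ref{real}), we obtain an inequality analogous to Jensen's formula:
\begin{equation}\label{jensen}
\sum_p\log p\,\sum_{i=1}^kv_p(\lambda(y_i))=\sum_{i=1}^k\log\lambda(y_i)\leq-km\log4.
\end{equation}

We need three lemmas. The first is analogous to Lelong's inequality. It is a familiar estimate from the integer Chebyshev problem, cf. \cite[Chapter 10]{Mo}.

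\begin{lemma}\label{l1}
One has $a\geq5^{k/2}$.
\end{lemma}

The second lemma says that a denominator of the node $y$ reappears, to a high power, in the numerator of the weight $\lambda(y)$. The estimates of denominators in its proof are those used in irrationality proofs with Legendre polynomials, see \cite{AR}.

\begin{lemma}\label{l2}
Let $y$ be a zero of $J$, and let $p$ be any prime.

{\rm (i)} If $v_p(y)\geq0$, then $v_p(\lambda(y))\geq|v_p(\kappa)|-2e_p(l+m)$.

{\rm (ii)} In all cases, $v_p(\lambda(y))\geq2n\,v_p^-(y)+|v_p(\kappa)|-2e_p(2l)$.
\end{lemma}

The third lemma removes the loss $2e_p$ at the large primes. This is where the condition $y\ne1/2$, which excludes the equator, is decisive.

\begin{lemma}\label{l3}
Let $y$ be a zero of $g$. Assume that $p>n/2$, $p>k+1$ and $v_p(y)=v_p(1-y)=0$. Then
$$
v_p(\lambda(y))=v_p(\kappa)-2v_p(J).
$$
\end{lemma}

\subsection{Proof of Lemma \ref{l1}}

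The numbers $g(0)$, $g(1)$ and $2^kg(1/2)$ are non-zero integers. The maximum of $\omega(t)^2|1-2t|$ on $[0,1]$ is attained where $(1-2t)^2=1/5$, and it equals $5^{-5/2}$. Therefore
$$
1\leq g(0)^2g(1)^2\,|2^kg(1/2)|=a^5\prod_{i=1}^k\omega(y_i)^2|1-2y_i|\leq a^5\,5^{-5k/2}.
$$

\subsection{Proof of Lemma \ref{l2}}

Write $v=v_p$. By (\ref{mono}), both $J$ and $J/\kappa$ have integer coefficients. Hence
\begin{equation}\label{cont}
v(J)\geq\max\{0,v(\kappa)\},\quad\mbox{that is,}\quad 2v(J)-v(\kappa)\geq|v(\kappa)|.
\end{equation}
Set $I:=\lambda(y)J'(y)$. From (\ref{gauss}) we get
\begin{equation}\label{I}
\lambda(y)=\frac{\omega(y)I^2}{\kappa},\qquad y^jI=\int_0^1t^j\,\frac{J(t)}{t-y}\,\omega(t)^m\,dt,\quad 0\leq j\leq n.
\end{equation}
The integrand is a polynomial of degree $j+l+m-1$. By Gauss' lemma, its valuation is $v(J)+v^-(y)$. Integrating it term by term, we find
\begin{equation}\label{vI}
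v(y^jI)\geq v(J)+v^-(y)-e_p(j+l+m).
\end{equation}

Assume $v(y)\geq0$, so that $v(\omega(y))\geq0$. Then (\ref{vI}) with $j=0$, together with (\ref{cont}) and (\ref{I}), gives (i). In this case (ii) follows from (i).

Assume $v(y)<0$, so that $v(\omega(y))=-2v^-(y)$. Now we take $j=n$ in (\ref{vI}) and get
$$
v(I)\geq v(J)+(n+1)v^-(y)-e_p(2l).
$$
Together with (\ref{cont}) and (\ref{I}), this gives (ii).

\subsection{Proof of Lemma \ref{l3}}

Write $v=v_p$ and $x:=1-2y$. Then $x\ne0$ and $v(x)\geq0$.

\begin{claim}\label{cl1}
One has $v(x)=0$.
\end{claim}

The argument is of the kind used by Schur \cite{Sc}. Let $\sigma:=\chi(n)$, so that $c_\sigma x^\sigma$ is the lowest term of $P_l^{(m)}$. By (\ref{rec}), all numbers $j!\,c_j/c_\sigma$ are integers. Since
$$
1+\sum_{j\geq\sigma+2}\frac{c_j}{c_\sigma}\,x^{j-\sigma}=0,
$$
some term of the sum has valuation $\leq0$. For the corresponding $j\geq2$ we have
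$$
(j-1)v(x)\leq(j-\sigma)v(x)\leq v(j!)\leq\frac{j-1}{p-1}.
$$
Thus $v(x)\leq1/(p-1)<1/k$, and the claim follows from (\ref{ram}).

\medskip
Let $F$ be the reduction of $p^{-v(J)}J$ modulo $p$. It is a non-zero polynomial of degree at most $n$, and it satisfies both relations in (\ref{ode}). The residue class $\bar y$ of $y$ is a zero of $F$. Denote its multiplicity by $\mu$.

Suppose that $\mu\geq2$. Comparing the coefficients of $(t-\bar y)^{\mu-2}$ in the differential equation, we get $\mu(\mu-1)\,\omega(\bar y)=0$. Since $\omega(\bar y)\ne0$, the prime $p$ divides $\mu(\mu-1)$, and so $\mu\geq p$. By symmetry, $1-\bar y$ is also a zero of $F$ of multiplicity $\mu$, and by Claim \ref{cl1} it is different from $\bar y$. Hence $n\geq2p$, contrary to the assumption.

So $\mu=1$, which means that $v(J'(y))=v(J)$. The lemma now follows from the formula for $\lambda(y)$ in (\ref{gauss}).

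\section{Proof of Theorem \ref{t2}}

In this section $m=0$ and $l=n$. Then $\kappa=1$, $J(0)=1$ and $J(1)=\pm1$. In particular, $v_p(J)=0$ for all $p$.

Assume that $L_{n,0}$ is reducible. Let $q$ be the least prime greater than $n$, so that $q<2n$. By Proposition \ref{p1}, there is an admissible divisor $g$ of degree
\begin{equation}\label{k}
1\leq k\leq q-1-2\lceil n/2\rceil.
\end{equation}
For $n\leq36$, the right side of (\ref{k}) is positive only when
\begin{equation}\label{list}
n\in\{7,8,13,14,19,20,23,24,25,26,31,32,33,34\}.
\end{equation}
Consecutive primes differ by at most $4$ up to $23$, and by at most $6$ up to $89$. The right side of (\ref{k}) is even and less than $q-n$. Using also Proposition \ref{p2} (i), we see that
\begin{equation}\label{kk}
k\leq2\ \mbox{ if }n\leq22,\qquad k\leq4\ \mbox{ if }n\leq88,\qquad k<n/5\ \mbox{ if }n\geq89.
\end{equation}
In particular, $n\geq7$ and $k+1\leq n/2$. Hence every prime $p>n/2$ satisfies $p>k+1$ and $p^2>2n$.

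\subsection{The main inequality}

Set $d_p:=e_p(n)$ for $p\leq n/2$ and $d_p:=0$ for $p>n/2$, and let $D_n:=\prod_pp^{d_p}$. Note that $e_p(2n)\leq d_p+1$ for every $p$. We claim that
\begin{equation}\label{loc0}
v_p(\lambda(y))\geq2n\,v_p^-(y)-2d_p-2v_p(a)
\end{equation}
for every prime $p$ and every zero $y$ of $g$. There are three cases.

1. If $v_p(y)<0$, then $v_p(a)\geq1$ by (\ref{lead}), and we apply Lemma \ref{l2} (ii).

2. If $v_p(y)\geq0$ and $p\leq n/2$, we apply Lemma \ref{l2} (i).

3. Let $v_p(y)\geq0$ and $p>n/2$. Since $J\in\Z[t]$ vanishes at $y$ and equals $\pm1$ at $0$ and at $1$, we have $v_p(y)=v_p(1-y)=0$. Lemma \ref{l3} gives $v_p(\lambda(y))=0$.

Insert (\ref{loc0}) into (\ref{jensen}) and use (\ref{lead}). The result is
$$
2(n-k)\log a-2k\log D_n\leq0.
$$
By Lemma \ref{l1}, this implies
\begin{equation}\label{main}
5^{(n-k)/2}\leq D_n.
\end{equation}

\subsection{End of the proof}

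We show that (\ref{main}) is false. For the degrees (\ref{list}) this is seen from the table below, in which we use (\ref{kk}) and the fact that $D_n$ is non-decreasing.
$$
\begin{array}{l|c|c|l}
n& n-k\geq&5^{(n-k)/2}>&D_n\leq\\ \hline
7,8&5&55&D_8=8\cdot3=24\\
13,14,19,20&11&6900&D_{20}=16\cdot9\cdot5\cdot7=5040\\
23,24,25,26&19&4\cdot10^6&D_{26}=16\cdot9\cdot25\cdot7\cdot11\cdot13=3603600\\
31,32,33,34&27&2\cdot10^9&D_{34}=2\cdot3\cdot17\cdot D_{26}=367567200
\end{array}
$$

Let $n\geq37$. For $p\leq n/2$ we have $e_p(n)\leq e_p(n/2)+1$, and $e_p(n)=e_p(n/2)$ if in addition $p>\sqrt n$. By Proposition \ref{p2} (ii),
$$
\log D_n\leq\psi(n/2)+\psi(\sqrt n)<0.52\,n+1.04\sqrt n.
$$
Since $\frac12\log5>0.8$, inequality (\ref{main}) gives
$$
0.28\,n-0.8\,k<1.04\sqrt n.
$$
For $37\leq n\leq88$, this and (\ref{kk}) yield $0.28\,n-3.2<1.04\sqrt n$, which is false. For $n\geq89$ they yield $0.12\,n<1.04\sqrt n$, which is false as well. Theorem \ref{t2} is proved.

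\section{Proof of Theorem \ref{t3}}

Assume that the theorem fails for some $\epsilon$. Then there is a sequence of pairs $(l,m)$ with $l\to\infty$ and $n\geq\epsilon l$ for which $L_{l,m}$ is reducible. All asymptotic statements below refer to this sequence. By the prime number theorem, the least prime $q>l+m$ satisfies $q=l+m+o(l)<2l$. Proposition \ref{p1} provides an admissible divisor $g$ of degree
$$
k=o(l).
$$

When $m>0$, the prime factors of $\kappa$ and the common prime factors of the coefficients of $J$ affect the main term of (\ref{jensen}). We count them by means of integer parts, as is done in the study of irrationality measures, see e.g. \cite{Ha}. Set
$$
\alpha_p:=\Big\lfloor\frac{l+m}p\Big\rfloor,\qquad\beta_p:=\Big\lfloor\frac np\Big\rfloor,\qquad
f_p:=\left\{\begin{array}{ll}\chi(\alpha_p+\beta_p),&\beta_p\leq1,\\[2pt]2-\chi(\alpha_p+\beta_p),&\beta_p\geq2.\end{array}\right.
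$$

\subsection{Local estimates}

\begin{claim}\label{cl2}
If $p^2>2l$, then $2v_p(J)-v_p(\kappa)=|v_p(\kappa)|=\chi(\alpha_p+\beta_p)$.
\end{claim}

Indeed, let $r,s\in\{0,\dots,p-1\}$ be the residues of $l$ and $m$ modulo $p$. Then
$$
v_p(\kappa)=2\lfloor l/p\rfloor-\alpha_p-\beta_p=\one_{s>r}-\one_{r+s\geq p},
$$
which gives the second equality. In view of (\ref{cont}), it remains to check that $v_p(J)\leq\max\{0,v_p(\kappa)\}$.

The polynomials $t^j(1-t)^{n-j}$, $0\leq j\leq n$, form a $\Z$-basis of the integer polynomials of degree at most $n$. So $v_p(J)$ is the least valuation of the coefficients in (\ref{bern}). For $0\leq j\leq l$, the valuation of $\binom lj$ is $1$ if the residue of $j$ exceeds $r$, and $0$ otherwise. The term $j=0$ of (\ref{bern}) shows that $v_p(J)\leq\one_{s>r}$. This suffices unless $s>r$ and $r+s\geq p$. In that case take $j=p-s$. Then $j\leq r$, and $j\leq n$ because the residue of $n$ is $r+p-s$. Moreover, $p$ divides $j+m$. Hence the $j$-th coefficient is prime to $p$, and $v_p(J)=0$. The claim is proved.

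\medskip
Set $b:=a\,|g(0)g(1)|$. This is a positive integer, and $b\leq a^3$ since the zeros of $g$ lie in $(0,1)$. For large $l$ and every zero $y$ of $g$ we have
\begin{equation}\label{loc}
v_p(\lambda(y))\geq2n\,v_p^-(y)-f_p-2v_p(b),\qquad p^2>2l.
\end{equation}
If $\beta_p\geq2$ or if $p$ divides $b$, this follows from Lemma \ref{l2} (ii) and Claim \ref{cl2}, because $e_p(2l)\leq1$. In the remaining case we have $p>n/2>k+1$, and $v_p(y)=v_p(1-y)=0$ since $p$ does not divide $b$. Then Lemma \ref{l3} and Claim \ref{cl2} give $v_p(\lambda(y))=-f_p$.

For $p^2\leq2l$ we simply use Lemma \ref{l2} (ii), noting that
$$
\sum_{p^2\leq2l}2e_p(2l)\log p\leq2\sqrt{2l}\,\log(2l)=o(l).
$$
Insert these estimates into (\ref{jensen}). Using (\ref{lead}), $b\leq a^3$ and $f_p\geq0$, we get
$$
(2n-6k)\,\frac{\log a}k+m\log4\leq\sum_pf_p\log p+o(l).
$$
Since $k=o(l)$, Lemma \ref{l1} yields
\begin{equation}\label{main2}
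n\log5+m\log4\leq\sum_pf_p\log p+o(l).
\end{equation}

\subsection{Summation over the primes}

Checking separately the cases $\beta_p=0,1,2$, odd $\beta_p\geq3$ and even $\beta_p\geq4$, we find
\begin{equation}\label{fp}
f_p\leq\chi(\alpha_p)+(2-\chi(\beta_p))\,\one_{p\leq n}-2\chi(\alpha_p)\,\one_{n/3<p\leq n}.
\end{equation}
By the prime number theorem,
$$
\sum_p\chi(\lfloor X/p\rfloor)\log p=\vartheta(X)-\vartheta(X/2)+\vartheta(X/3)-\dots=X\log2+o(X).
$$
So the first two terms of (\ref{fp}) contribute to the sum in (\ref{main2}) the amount
$$
(l+m)\log2+(2-\log2)n+o(l)=m\log4+2n+o(l).
$$

Set $\rho:=(l+m)/n$, so that $1\leq\rho\leq2/\epsilon$. The primes $n/3<p\leq n$ with odd $\alpha_p$ are those in a bounded number of intervals. Hence
$$
\sum_{n/3<p\leq n}\chi(\alpha_p)\log p=nM(\rho)+o(l),\qquad M(\rho):=\rho\int_\rho^{3\rho}\chi(\lfloor u\rfloor)\,\frac{du}{u^2}.
$$
After division by $n$, inequality (\ref{main2}) gives
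\begin{equation}\label{last}
\log5\leq2-2M(\rho)+o(1).
\end{equation}

\begin{claim}\label{cl3}
One has $M(\rho)>1/5$ for all $\rho\geq1$.
\end{claim}

Indeed, the integral of $\chi(\lfloor u\rfloor)-1/2$ over any interval is at most $1/2$ in absolute value. By the second mean value theorem, $M(\rho)\geq1/3-1/(2\rho)$, and this is at least $5/24$ for $\rho\geq4$. For $\rho\leq4$ we keep only the following parts of $[\rho,3\rho]$, inside which $\lfloor u\rfloor$ is odd:
$$
\begin{array}{c|l|l|c}
\mbox{range of }\rho&\mbox{intervals}&\mbox{contribution}&\mbox{minimum}\\ \hline
{[1,4/3]}&{[\rho,2]}&1-\rho/2&1/3\\
{[4/3,5/3]}&{[\rho,2],\ [3,4]}&1-5\rho/12&11/36\\
{[5/3,2]}&{[\rho,2],\ [3,4],\ [5,3\rho]}&2/3-13\rho/60&7/30\\
{[2,3]}&{[3,4],\ [5,6]}&7\rho/60&7/30\\
{[3,4]}&{[\rho,4],\ [5,6],\ [7,8]}&1-167\rho/840&43/210
\end{array}
$$
All the minima exceed $1/5$, which proves the claim.

\medskip
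By (\ref{last}) and Claim \ref{cl3}, we get $\log5\leq8/5$. But $\log5=1.609\ldots$ This contradiction proves Theorem \ref{t3}.

\section{Multi-dimensional Extensions}

Write the points of $S^d$, $d\geq3$, as $(\sqrt{1-x^2}\,\eta,x)$ with $\eta\in S^{d-1}$. A spherical harmonic of degree $s$ is a sum of terms
$$
(1-x^2)^{j/2}P_{s-j}^{(m,m)}(x)\,Y_j(\eta),\qquad 0\leq j\leq s,\quad m=j+d/2-1,
$$
where $Y_j$ is a spherical harmonic of degree $j$ on $S^{d-1}$. The sum vanishes on $\{x=x_0\}$ if and only if each term does.

1. If $d$ is even, then $m$ is an integer, and Proposition \ref{p3} applies with $l=s+d/2-1$. We obtain: {\it For even $d$, a $(d-1)$-dimensional sphere in $S^d$ lies in the nodal sets of spherical harmonics of infinitely many degrees if and only if it is a great sphere.} Consequently, Corollary \ref{c1} holds for the cones of revolution, other than hyperplanes, in every odd-dimensional space $\R^{d+1}$.

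2. For $d=3$ this statement is false. If $\theta_0\in(0,\pi)$ is a rational multiple of $\pi$, then the zonal harmonics $\sin((s+1)\theta)/\sin\theta$, $x=\cos\theta$, vanish at $\theta=\theta_0$ for infinitely many $s$. Our argument does not cover the odd dimensions $d\geq5$.

\end{document}
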